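# THE EXACT BIAS EXPONENT OF POWER SERIES ESTIMATORS IN A SEMIPARAMETRIC PARTIALLY LINEAR VARYING COEFFICIENT MODEL

Claude

*Autonomous unpublished manuscript*

We find the exact order of the pointwise bias of power series least squares when the design is only known to be bounded above and below. If the ratio of the bounds is $\Lambda$ and the coefficient functions have smoothness $s$, the worst bias at degree $K$ is of order $K^{\theta-s}$, where $\theta=1/2-\epsilon/\pi$. The angle $\epsilon$ solves $\tan\epsilon-\epsilon=\pi/(\Lambda-1)$ for one unknown function, and $\cos\epsilon=(\Lambda-1)/(\Lambda+1)$ for two or more. This gives a necessary and sufficient undersmoothing condition for asymptotic normality. It also shows that no choice of degree in the usual range attains the optimal rate, whereas an average over degrees does. The same argument determines the sharp growth rate of orthonormal polynomials in Steklov's problem for weights bounded on both sides.

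**1. Introduction.** Series least squares is a standard way of fitting regression models that contain unknown functions. A leading example is the partially linear varying coefficient model

$$Y_i=w_i^\top\gamma+x_i^\top\beta(z_i)+u_i,\qquad i=1,\ldots,n,\tag{1}$$

where $\gamma$ is a vector of constants and $\beta(\cdot)$ is a vector of smooth functions. It contains the partially linear model of Robinson (1988) and the varying coefficient model of Hastie and Tibshirani (1993). Ahmad, Leelahanon and Li (2005) fit (1) by splines or power series and prove that $\hat\gamma$ is $\sqrt n$-normal, and efficient under homoskedasticity. They also identify the main weakness of the method. There was no limit theory for $\hat\beta(z)$ under optimal smoothing, because the bias of a series estimator was not understood.

For local bases this difficulty has largely been overcome; see Zhou, Shen and Wolfe (1998), Huang (2003), Chen and Christensen (2015) and Cattaneo, Farrell and Feng (2020). Projection on such a basis is stable in the supremum norm, so the bias is at most a constant times the best approximation error.

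Power series are different. Let $z$ be scalar and let $\beta$ have smoothness $s$. At an interior point, the estimator of degree $K$ has standard error of order $\sqrt{K/n}$ and bias $O(L_KK^{-s})$, where $L_K$ is the Lebesgue function of the projection. Belloni, Chernozhukov, Chetverikov and Kato (2015) state their conditions in terms of such a factor. For the uniform design, $L_K$ is logarithmic. Under the customary assumption that the design density is bounded above and away from zero, the elementary bound is $L_K=O(K^{1/2})$. It leads to the condition $\sqrt nK^{-s}\to0$ of Newey (1997). The true order of $L_K$ decides how much undersmoothing is needed, and whether the rate of Stone (1980) can be reached.

This question is tied to an old problem in analysis. Steklov conjectured in 1921 that the orthonormal polynomials of a weight bounded away from zero are bounded at interior points. Rakhmanov (1979) disproved this, and Aptekarev, Denisov and Tulyakov (2016) showed that the worst growth is of order $K^{1/2}$. For weights on the circle that are also bounded above, Denisov (2018) proved that a power of $K$ can still occur, while an argument of Nazarov keeps the exponent below $1/2$. See also Denisov and Rush (2017) and Alexis, Aptekarev and Denisov (2022). The upper and lower exponents in that work do not match, and to our knowledge the correct one has not been found for any ratio of the bounds.

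In this paper we find the exponent for every ratio, for scalar and for matrix weights, with upper and lower bounds that agree up to constants. Three ingredients are used. The first is a sharp weighted Bernstein inequality (Lemma A.2). The second is an analytic multiplier that converts this inequality into decay of the reproducing kernel. The third is an explicit least favorable design. Deriving a regularity exponent from a sharp one-dimensional inequality is in the spirit of Piccinini and Spagnolo (1972), who did so for elliptic equations. Weights that oscillate at the frequency of the polynomial are familiar from the work on Steklov's problem cited above. Our remedy for the loss, averaging over degrees, rests on a classical summability argument of Freud (1971).

**2. Estimation.** In (1), let $w_i$ be $q\times1$, let $x_i$ be $d\times1$, and let $z_i\in[-1,1]$ have density $f$. Let $\mathcal P_K$ be the space of $\mathbb R^d$-valued polynomials of degree at most $K$. The power series estimator $(\hat\gamma_K,\hat\beta_K)$ minimizes

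$$\sum_{i=1}^n\big(Y_i-w_i^\top g-x_i^\top p(z_i)\big)^2\qquad\text{over }g\in\mathbb R^q,\ p\in\mathcal P_K.\tag{2}$$

Let $(\gamma_K,\beta_K)$ minimize the expectation of (2). Throughout we fix a point $z_0\in(-1,1)$ and a coordinate $l$. The asymptotic bias is $b_K=\beta_{K,l}(z_0)-\beta_l(z_0)$. It depends on the design mainly through the matrix weight $f(z)E[x_ix_i^\top|z_i=z]$, whose scale is immaterial.

DEFINITION 2.1. For $\Lambda>1$, let $\mathcal M_d(\Lambda)$ be the set of measurable symmetric $d\times d$ matrix functions on $[-1,1]$ with $I\preceq M(z)\preceq\Lambda I$. Define $\epsilon\in(0,\pi/2)$ by

$$\tan\epsilon-\epsilon=\frac{\pi}{\Lambda-1}\quad\text{if }d=1,\qquad\cos\epsilon=\frac{\Lambda-1}{\Lambda+1}\quad\text{if }d\ge2,\tag{3}$$

and put $\theta=\theta_d(\Lambda)=1/2-\epsilon/\pi\in(0,1/2)$.

Let $\Pi_K$ be the orthogonal projection on $\mathcal P_K$ for the inner product $\int_{-1}^1g^\top Mh\,dz$. Let $\|\cdot\|_{C^s}$ be the Hölder norm, in which the derivative of order $\lceil s\rceil-1$ has Hölder exponent $s-\lceil s\rceil+1$. Define

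$$L_K(M)=\sup_{\|g\|_\infty\le1}|(\Pi_Kg)_l(z_0)|,\qquad B_K(M)=\sup_{\|\beta\|_{C^s}\le1}|(\Pi_K\beta)_l(z_0)-\beta_l(z_0)|.$$

We write $a_K\asymp a_K^*$ if the ratio stays between two positive constants for all large $K$. Our main result is the following.

THEOREM 2.1. *Let $d\ge1$, $\Lambda>1$ and $s>0$.*

(i) *We have*

$$\sup_{M\in\mathcal M_d(\Lambda)}L_K(M)\asymp K^{\theta},\qquad\sup_{M\in\mathcal M_d(\Lambda)}B_K(M)\asymp K^{\theta-s}.$$

(ii) *The upper bounds in* (i) *remain true if $I\preceq M\preceq\Lambda I$ holds only in a neighborhood of $z_0$, and the eigenvalues of $M$ are bounded above and away from zero elsewhere.*

(iii) *For every positive sequence $\delta_K\to0$, there are one $M\in\mathcal M_d(\Lambda)$ and one $\beta$ with $\|\beta\|_{C^s}\le1$ such that*

$$\limsup_{K\to\infty}\frac{|(\Pi_K\beta)_l(z_0)-\beta_l(z_0)|}{\delta_KK^{\theta-s}}=\infty.$$

All proofs are in the Appendix. Since $\theta\to0$ as $\Lambda\to1$, part (ii) shows that the loss is smaller than any power of $K$ when $M$ is continuous at $z_0$.

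To apply the theorem to (2) we use the following assumptions. In them $C_0$ is a constant, sufficiently large in terms of $d$, $q$ and $\Lambda$.

ASSUMPTION 2.1. (i) The observations are i.i.d., and $|w_i|$, $|x_i|$ and $f$ are at most $C_0$. (ii) Given $(w_i,x_i,z_i)$, the error has mean zero, variance at least $1/C_0$ and fourth moment at most $C_0$. (iii) $E[(w_i^\top g-x_i^\top h(z_i))^2]\ge|g|^2/C_0$ for every vector $g$ and function $h$.

ASSUMPTION 2.2. $f(z)E[x_ix_i^\top|z_i=z]=\lambda M(z)$ for some $M\in\mathcal M_d(\Lambda)$ and some constant $\lambda\ge1/C_0$.

ASSUMPTION 2.3. (i) $\|\beta\|_{C^s}\le1$ for some $s>1$. (ii) $K=K_n\to\infty$ and $K^2\log K/n\to0$.

Assumption 2.1(iii) is the identification condition for $\gamma$. No smoothness is imposed on the design, or on the projection of $w_i$ on the varying coefficient functions. Below, suprema and uniformity refer to all distributions that satisfy these assumptions.

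Let $X_{K,i}$ be the regressor vector in (2), and let the vector $\ell_K$ represent the functional $(g,p)\mapsto p_l(z_0)$. Put

$$\psi_{K,i}=\ell_K^\top(E[X_{K,i}X_{K,i}^\top])^{-1}X_{K,i},\qquad V_K=E[\psi_{K,i}^2u_i^2].$$

THEOREM 2.2. *Under Assumptions 2.1–2.3:*

(i) *$V_K\asymp K$ and $\sqrt{n/V_K}\,(\hat\beta_{K,l}(z_0)-\beta_l(z_0)-b_K)\to N(0,1)$ in distribution, uniformly.*

(ii) *$\sup|b_K|\asymp K^{\theta-s}$.*

(iii) *$\sqrt{n/V_K}\,(\hat\beta_{K,l}(z_0)-\beta_l(z_0))\to N(0,1)$ uniformly if and only if*

$$n/K^{2(s-\theta)+1}\to0.\tag{4}$$

*If the ratio in* (4) *tends to infinity, the smallest coverage probability of the normal confidence interval tends to zero.*

Condition (4) is strictly weaker than $\sqrt nK^{-s}\to0$. It is violated by a power of $n$ at the usual choice $K\asymp n^{1/(2s+1)}$. By (i) and (ii), the best uniform rate of the estimator over the degrees in Assumption 2.3 is

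$$n^{-(s-\theta)/(2(s-\theta)+1)}.$$

Thus least squares loses exactly $\theta$ derivatives.

The loss can be avoided without leaving power series. Let $\bar\beta_K$, $\bar b_K$ and $\bar\psi_{K,i}$ be the averages of $\hat\beta_k$, $b_k$ and $\psi_{k,i}$ over $K\le k<2K$. Put $\bar V_K=E[\bar\psi_{K,i}^2u_i^2]$ and $e_K(\beta)=\inf_{p\in\mathcal P_K}\|\beta-p\|_\infty$.

THEOREM 2.3. *Under Assumptions 2.1–2.3, $\bar V_K\asymp K$ and*

$$\sqrt{n/\bar V_K}\,(\bar\beta_{K,l}(z_0)-\beta_l(z_0)-\bar b_K)\to N(0,1)$$

*uniformly. Moreover, $|\bar b_K|\le K^{-1}\sum_{k=K}^{2K-1}|b_k|\le Ce_K(\beta)$.*

By Jackson's theorem [Lorentz (1966)], $e_K(\beta)\le CK^{-s}$. Hence the averaged estimator attains the rate $n^{-s/(2s+1)}$ at $K\asymp n^{1/(2s+1)}$, whatever the value of $\Lambda$. If $s$ is an integer and $\beta$ is a fixed function with $s$ continuous derivatives, then $e_K(\beta)=o(K^{-s})$. In that case the averaged estimator is asymptotically normal around the truth at this same $K$.

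**3. Numerical values of the exponent.** Table 1 is computed from (3). The exponent is larger for $d\ge2$, and it does not increase further with $d$.

TABLE 1. *The exponent $\theta_d(\Lambda)$*

| | $\Lambda=2$ | $\Lambda=5$ | $\Lambda=10$ | $\Lambda=100$ |
|---|---|---|---|---|
| $d=1$ | 0.07 | 0.16 | 0.22 | 0.36 |
| $d\ge2$ | 0.11 | 0.23 | 0.31 | 0.44 |

As $\Lambda\to1$, we have $\theta_1\sim(\Lambda-1)/\pi^2$ and $\theta_2\sim(\Lambda-1)/(2\pi)$. As $\Lambda\to\infty$,

$$\tfrac12-\theta_1\sim\pi^{-1}(3\pi/\Lambda)^{1/3},\qquad\tfrac12-\theta_2\sim(2/\pi)\Lambda^{-1/2}.$$

The least favorable designs explain the difference. For $d=1$, the design is close to a square wave of frequency $2K$ in $\arccos z$, whose phase shifts near $z_0$. For $d\ge2$, the eigenvectors of $M$ can rotate instead, which uses the whole range $[1,\Lambda]$ at every point. These are worst cases. Theorem 2.3 shows that, for a fixed distribution, only a small fraction of the degrees can be badly affected.

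**4. An application to Steklov's problem.** Let $d=1$, and let $p_0,p_1,\ldots$ be the orthonormal polynomials of a weight $M$ on $[-1,1]$.

THEOREM 4.1. *Let $z_0\in(-1,1)$ and $\theta=\theta_1(\Lambda)$. Then*

$$\sup_{1\le M\le\Lambda}\ \max\{|p_K(z_0)|,|p_{K+1}(z_0)|\}\asymp K^\theta.$$

*For every positive sequence $\delta_K\to0$, there is one weight $1\le M\le\Lambda$ with $\limsup_K|p_K(z_0)|/(\delta_KK^\theta)=\infty$.*

**5. Possible extensions.** Under heteroskedasticity, Ahmad, Leelahanon and Li (2005) divide (1) by the conditional standard deviation $\sigma_i$ of the error. When $\sigma_i$ is known, our theorems apply to the divided model, with weight $f(z)E[x_ix_i^\top/\sigma_i^2|z_i=z]$. A rough variance function can therefore cause the loss in $\hat\beta$ even under a uniform design. We have not treated the endpoints $z_0=\pm1$, a multivariate $z$, or degrees chosen by cross-validation.

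## APPENDIX

The letters $C$ and $c$ denote positive constants that do not depend on $K$, on $n$ or on the member of the class under consideration. Lemmas A.1–A.3 appear at the end. Put $\alpha=2\epsilon/\pi=1-2\theta\in(0,1)$.

Write $z_0=\cos t_0$ with $0<t_0<\pi$, and substitute $z=\cos(t+t_0)$. The variable $t$ runs over the circle, and $|t|$ is its distance from $0$. Unmarked integrals and the norm $\|\cdot\|_2$ refer to $dt$ on the circle, and a prime denotes $d/dt$. Set

$$\omega=|\sin(t+t_0)|,\qquad\omega_K=\omega+1/K,\qquad W=\omega M,\qquad\xi=1-e^{it}.$$

Note that $\operatorname{Re}\xi\ge0$ and $2|t|/\pi\le|\xi|\le|t|$. Let $\mathcal T_K$ be the space of $\mathbb R^d$-valued trigonometric polynomials of degree at most $K$. Define the reproducing kernels $\kappa\in\mathcal P_K$ and $U\in\mathcal T_K$ by

$$\int_{-1}^1\kappa^\top Mp\,dz=p_l(z_0)\quad(p\in\mathcal P_K),\qquad\int U^\top Wv=v_l(0)\quad(v\in\mathcal T_K).\tag{5}$$

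Then $L_K(M)=\int_{-1}^1|M\kappa|\,dz$. The weight $W$ is invariant under $t\mapsto-t-2t_0$, so

$$\tilde\kappa(t):=\kappa(\cos(t+t_0))=U(t)+U(-t-2t_0).$$

PROOF OF THEOREM 2.1. We prove the upper bounds first, in the form (ii). The lower bounds and part (iii) follow.

PROOF OF THE UPPER BOUNDS. Fix $r_*\in(0,1/4)$ such that $\omega\ge c$ and $I\preceq M\preceq\Lambda I$ on $|t|\le4r_*$. Put

$$H=|U|^2+|U'|^2/K^2,\qquad\mathcal E(r)=\int_{|t|\ge r}|U|^2\omega.$$

By (5), $\mathcal E(0)\le CU_l(0)$. By Lemma A.1, $H(0)\le CK\mathcal E(0)$. Hence $\mathcal E(0)\le CK$ and, using the lemma again,

$$\int H\omega_K\le CK,\qquad H(0)\le CK^2.\tag{6}$$

Lemma A.1 with $m(t)=(1+K\operatorname{dist}(t,\{|t|\ge r\}))^{-1}$ gives

$$\int_{|t|\ge r}H\omega_K\le C\mathcal E(r/2)+CK(1+Kr)^{-1}.\tag{7}$$

We shall prove that

$$\mathcal E(r)\le CK(1+Kr)^{-\alpha}\qquad(0\le r\le\pi).\tag{8}$$

Given (7) and (8), the Cauchy–Schwarz inequality on dyadic annuli yields

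$$\int_{|t|\le r}|U|\omega_K\le C\sum_{2^j\le2(1+Kr)}2^{j(1-\alpha)/2}\le C(1+Kr)^\theta.\tag{9}$$

Thus $L_K\le CK^\theta$, and Jackson's theorem gives $B_K\le C(1+L_K)K^{-s}\le CK^{\theta-s}$.

To prove (8), let $r_1\le r_*/4$ be a small constant, chosen at the end. No constant before that choice depends on $r_1$. Define

$$\mathcal N=\sup_{0<r\le r_1}(Kr)^\alpha\mathcal E(r).$$

It suffices to show that $\mathcal N\le CK$. Radii below $1/K$ are covered by (6), so fix $1/K\le r\le r_1$.

*Step 1: A multiplier.* Let

$$\rho(t)=\Big(Kr\,\frac{\xi+1/K}{\xi+r}\Big)^\alpha.$$

Then $\rho(0)=1$, $|\rho|\asymp(1+K\min(|t|,r))^\alpha$ and $|\rho'|\le C|\rho|/(|t|+1/K)$. The fraction equals $1-(r-1/K)/(\xi+r)$, and $|\xi+r|^2\ge|\xi|^2+r^2$. Therefore

$$|\arg\rho|\le\alpha\arctan(r/|\xi|)\le\epsilon.\tag{10}$$

It follows that

$$\operatorname{Re}\rho-|\operatorname{Im}\rho|\cot\epsilon=|\rho|\,\frac{\sin(\epsilon-|\arg\rho|)}{\sin\epsilon}\ge c(Kr)^\alpha\mathbf 1\{|t|\ge r\}.\tag{11}$$

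As a function of $\xi$, $\rho$ is analytic off $[-r,-1/K]$. Cauchy's formula around this cut gives

$$\rho=(Kr)^\alpha-\int_{1/K}^r\frac{\nu(y)}{\xi+y}\,dy,\qquad\nu(y)=\frac{\sin\pi\alpha}{\pi}\Big(Kr\,\frac{y-1/K}{r-y}\Big)^\alpha.$$

Here $0\le\nu(y)\le(Ky)^\alpha(1-y/r)^{-\alpha}$. Consequently $\int\nu(y)y^{-p}dy\le CK^{p-1}$ for $p=2$ and $p=5/2$, and $\int\nu(y)y^{-1}dy\le CK^\alpha$.

*Step 2: A test function.* Let $F=U+iU'/K$. Its Fourier coefficients are $(1-j/K)\hat U(j)$. Since $\rho$ has only nonnegative frequencies, $\rho F$ has none below $-K$. Let $g$ be the part of $\rho F$ with frequencies above $K$. With $\tau=1/(1+y)$, we have $1/(\xi+y)=\sum_{j\ge0}\tau^{j+1}e^{ijt}$. This gives

$$g=-e^{i(K+1)t}\int_{1/K}^r\frac{\tau\nu(y)c_y}{\xi+y}\,dy,$$

where

$$c_y=\frac1K\sum_{j\ge0}j\tau^j\hat U(K-j)=\frac1{2\pi K}\int Ue^{-iKt}\frac{\tau e^{it}}{(1-\tau e^{it})^2}.$$

By (6) and the Cauchy–Schwarz inequality,

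$$|c_y|\le CK^{-1/2}\Big(\int\frac{dt}{\omega_K(|t|+y)^4}\Big)^{1/2}\le CK^{-1/2}\big(y^{-3/2}+\sqrt{\log K}\big).$$

Also $\|1/(\xi+y)\|_2\le Cy^{-1/2}$. The moment bounds for $\nu$ now give $\|g\|_2\le C\sqrt K$ and $|g(0)|\le CK$.

The function $v=\operatorname{Re}(\rho F-g)$ belongs to $\mathcal T_K$, and $|v(0)|\le CK$. Inserting it in (5) and using (6), we obtain

$$\int(\operatorname{Re}\rho)\,U^\top WU\le\frac1K\Big|\int(\operatorname{Im}\rho)\,U^\top WU'\Big|+CK.\tag{12}$$

*Step 3: Localizing the Bernstein inequality.* Let $r_j=2^j/K$, and let $J$ be the largest integer with $r_J\le r_*$. Take a partition of unity $1=\chi_\infty+\sum_{j=0}^J\chi_j$ with the following properties. The function $\chi_j$ has Lipschitz constant at most $C/r_j$. It is supported in $I_j=\{r_j/2\le|t|\le2r_j\}$, except that $I_0=\{|t|\le2r_0\}$. The function $\chi_\infty$ is supported in $|t|\ge r_*/2$.

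On the support of $\chi_\infty$, (10) gives $|\operatorname{Im}\rho|\le Cr(Kr)^\alpha$. By (7), this piece contributes at most $Cr_1\mathcal N+CK$ to the right side of (12).

Now fix $j\le J$. Let $b$ be $\omega\chi_j$ times the positive or the negative part of $\operatorname{Im}\rho$. With $h_j=(K\min(r_j,r))^\alpha\le2^{j\alpha}$, we have $0\le b\le Ch_j$, and $b$ has Lipschitz constant at most $Ch_j/r_j$.

Put $D=\lceil K2^{-j/2}\rceil$. Let $\tilde b$ be the convolution of $b$ with a Jackson kernel, that is, a nonnegative trigonometric polynomial of degree at most $D$ that has integral one and is bounded by $CD(1+D|t|)^{-8}$. By the Fejér–Riesz theorem, $\tilde b=f_1^2+f_2^2$ for real trigonometric polynomials $f_1,f_2$ of degree at most $D$.

Let $\tilde M$ equal $M$ on $|t|\le4r_*$ and $I$ elsewhere. Apply Lemma A.2 to $f_1U$ and $f_2U$, and add the results:

$$\Big|\int\tilde b\,U^\top\tilde MU'+\frac12\int\tilde b'\,U^\top\tilde MU\Big|\le(K+D)\cot\epsilon\int\tilde b\,U^\top\tilde MU.$$

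Since $\tilde M=M$ on the support of $b$, this implies

$$\frac1K\Big|\int b\,U^\top MU'\Big|\le\cot\epsilon\int b\,U^\top MU+C\int\Delta H,\tag{13}$$

where $\Delta=|b-\tilde b|+(|\tilde b'|+D\tilde b)/K$.

We have $\Delta\le Ch_j2^{-j/2}$ everywhere, and $\Delta\le Ch_j(D\delta)^{-7}$ at distance $\delta$ from $I_j$. Use the first bound on $r_j/4\le|t|\le4r_*$, where $\omega\ge c$, and also on $|t|<r_0/4$ when $j=0$. Use the second bound elsewhere, noting that $Dr_j\ge2^{j/2}$, $D\ge\sqrt K$ and $\omega_K\ge1/K$. The result is

$$\Delta\le C\omega_K\big(h_j2^{-j/2}\mathbf 1\{|t|\ge r_j/4\}+2^{-j}\big).$$

The definition of $\mathcal N$ and (6) give $h_j\mathcal E(r_j/8)\le C\min(\mathcal N,2^jK)$. Hence, by (6) and (7),

$$\int\Delta H\le C2^{-j/2}\{\min(\mathcal N,2^jK)+K\}.$$

The sum of these bounds over $j$ is at most $C\sqrt{K\mathcal N}+CK$.

*Step 4: Conclusion.* Sum (13) over $j$ and over both signs, and insert the result in (12). By (11),

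$$(Kr)^\alpha\mathcal E(r)\le CK+C\sqrt{K\mathcal N}+Cr_1\mathcal N.$$

Take the supremum over $r$ and choose $r_1$ with $Cr_1\le1/2$. Then $\mathcal N\le CK$, which proves (8). $\square$

PROOF OF THE LOWER BOUNDS. Let $N=\lceil s\rceil$ and fix any $r<\min(t_0,\pi-t_0)$. We construct a weight $M^*$, depending on $K$, with the following property. For large $K$, every $M\in\mathcal M_d(\Lambda)$ that equals $M^*$ on $|t|\le r$ satisfies

$$\int_{-1}^1|\kappa|(1-z^2)^N\,dz\ge c_rK^\theta.\tag{14}$$

In particular, $L_K(M)\ge c_rK^\theta$.

*Step 1: The design.* Let $R$ be a large constant, chosen below, and take $K\ge R$. Put

$$y=R/K,\qquad a=(\xi+y)^{-\theta},\qquad\phi_0=\pi\theta=\pi/2-\epsilon.$$

The function $a$ has only nonnegative frequencies and $a(0)=y^{-\theta}$. Also $|a|\le C(|t|+y)^{-\theta}$ and $|a'|\le C|a|/(|t|+y)$. Call a quantity *negligible* if it is at most $CR^{-1/2}y^{-\theta}$, with $C$ independent of $R$. Since $\|a'\|_2\le Cy^{-1/2-\theta}$, the quantity $K^{-1/2}\|a'\|_2$ is negligible.

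Write $\bar a/a=e^{i\phi}$ with $\phi=2\theta\arg(\xi+y)$, so that $\phi_0-|\phi|\ge cy/(|t|+y)$. Define $\zeta=(\cos\phi_0-e^{i\phi})/\sin\phi_0$. Then $|\zeta'|\le C/(|t|+y)$ and

$$1-|\zeta|^2=\frac{2\cos\phi_0(\cos\phi-\cos\phi_0)}{\sin^2\phi_0}\ge\frac{cy}{|t|+y}.\tag{15}$$

Suppose first that $d=1$. Consider the function on the unit circle that equals $\Lambda$ on the arc of half-width $\epsilon$ around $1$, and equals $1$ elsewhere. Its Fourier coefficients are

$$\sigma_0=1+(\Lambda-1)\epsilon/\pi,\qquad\sigma_j=(\Lambda-1)\sin(j\epsilon)/(\pi j).$$

By (3), $\sigma_1=\sigma_0\cos\epsilon=\sigma_0\sin\phi_0$. Let $M^*$ be the harmonic extension of this function, evaluated at $\zeta(t)e^{2iKt}$. Then $1\le M^*\le\Lambda$ and

$$M^*=\sum_{j\in\mathbb Z}\mu_j(t)e^{2ijKt},\qquad\mu_j=\sigma_j\zeta^j,\quad\mu_{-j}=\bar\mu_j\quad(j\ge0).$$

If $d\ge2$, identify the plane spanned by coordinate $l$ and one other coordinate with $\mathbb C$, taking coordinate $l$ as the real part. Let $M^*$ act on this plane by

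$$M^*v=\mu_0v+\mu_1e^{2iKt}\bar v,\qquad\mu_0=(\Lambda+1)/2,\quad\mu_1=(\Lambda-1)\zeta/2,$$

and as the identity on the other coordinates. This map is symmetric, with eigenvalues $\mu_0\pm|\mu_1|\in[1,\Lambda]$ on the plane.

In both cases (3) gives

$$\mu_1=\mu_0(\cos\phi_0-\bar a/a).\tag{16}$$

*Step 2: A nearly orthogonal polynomial.* Fix a polynomial $\chi$ in $e^{it}$ with $\chi=1$ at $t=0$, $\chi=0$ at $t=-2t_0$, and $|\chi|\le C\omega^{2N+1}$. Take $K\ge\deg\chi$, and put $\mathcal I=\int|\tilde\kappa||\chi|$.

Let $a_K$ be the Fourier partial sum of $a$ of degree $K$. Then $|a(0)-a_K(0)|$ and $\sqrt K\|a-a_K\|_2$ are both at most $CK^{-1/2}\|a'\|_2$, so they are negligible. Let $v=\overline{\chi a_K}\,e^{iKt}$ if $d\ge2$, and let $v$ be the real part of this function if $d=1$. Then $v\in\mathcal T_K$, and (5) gives

$$\int\tilde\kappa^\top Wv=v_l(0)+v_l(-2t_0)=a_K(0).$$

By (6), replacing $a_K$ with $a$ in this identity causes a negligible error. Next, $|W-\omega(0)M^*|\le C_r|t|$ and $|t||a|\le C$. Hence replacing $W$ with $\omega(0)M^*$ causes an error of at most $C_r\mathcal I$.

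When $d=1$, the harmonics $j\ne0,-1$ of $M^*$ contribute a negligible amount. To see this, note that $\tilde\kappa\bar\chi e^{i(2j+1)Kt}$ has $L_2$ norm at most $C\sqrt K$, and that all its frequencies have modulus at least $|j|K/2$. Its integral against $\bar a\mu_j$ is therefore at most

$$C|j|^{-1}K^{-1/2}\|(\bar a\mu_j)'\|_2.$$

By (15), $|\zeta|^{|j|-1}\le C\{(|t|+y)/(|j|y)\}^{1/4}$. Together with $|\sigma_j|\le C/|j|$, this gives

$$\|(\bar a\mu_j)'\|_2\le C|j|^{-1/4}y^{-1/2-\theta}.$$

The sum of these contributions over $j$ is negligible.

For every $d$, what remains is $\omega(0)$ times the real part of

$$\int k\,(\mu_0\overline{\chi a}+\mu_1\chi a)e^{iKt},$$

where $k$ is a trigonometric polynomial of degree at most $K$ with $|k|\le|\tilde\kappa|$. By (16), the expression in parentheses equals

$$\mu_0\cos\phi_0\,\chi ae^{it}+\mu_0\cos\phi_0\,\chi a\xi+\mu_0(\bar\chi-\chi)\bar a.$$

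After multiplication by $e^{iKt}$, the first term has only frequencies above $K$, so it contributes zero. The other two terms are bounded by $C|\chi|$. We conclude that

$$y^{-\theta}\le C_r\mathcal I+CR^{-1/2}y^{-\theta}.$$

Fixing $R$ large gives $\mathcal I\ge c_rK^\theta$. Since $|\chi|\le C\omega^{2N+1}$, this proves (14).

*Step 3: A smooth function with large bias.* Let $\kappa^*$ be the convolution of $|\tilde\kappa|$ with $K/(1+K^2\sin^2(t/2))$. By symmetry, $\kappa^*$ is a function of $z$. The $j$th derivatives in $t$ of both $\tilde\kappa$ and $\kappa^*$ are at most $C_jK^j\kappa^*$; for $\tilde\kappa$ this is Lemma A.1(i). Since $d/dz=\pm\omega^{-1}d/dt$, the function

$$G=(1-z^2)^N\kappa/\kappa^*$$

has $j$th derivative in $z$ at most $CK^j$ for $j\le N$. Hence $\|G\|_\infty\le C$ and $\|G\|_{C^s}\le CK^s$.

The convolution of $\omega^2$ with the same kernel is at most $C\omega_K$. So (9) gives

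$$\int_{-1}^1\kappa^*(1-z^2)^Ndz\le C\int|\tilde\kappa|\omega_K\le CK^\theta.$$

By the Cauchy–Schwarz inequality and (14),

$$(\Pi_KG)_l(z_0)\ge\int_{-1}^1\frac{|\kappa|^2}{\kappa^*}(1-z^2)^Ndz\ge\frac{c_r^2K^{2\theta}}{CK^\theta}.$$

Taking $\beta=cK^{-s}G$ shows that $B_K(M)\ge c_r'K^{\theta-s}$ for large $K$. $\square$

PROOF OF (iii). The set $\mathcal M_d(\Lambda)$ is complete in the $L_1$ metric, and $\kappa$ depends continuously on $M$. Hence, for each integer $m$, the set

$$\{M:B_K(M)\le m\delta_KK^{\theta-s}\text{ for all }K\}$$

is closed. It has empty interior, because any $M$ can be changed to $M^*$ on an arbitrarily short interval, with $K$ as large as we wish. By Baire's theorem, some $M$ lies in none of these sets. The uniform boundedness principle on the Hölder space then supplies $\beta$. $\square$

PROOF OF THEOREMS 2.2 AND 2.3. Assumptions 2.1 and 2.2 imply

$$E[(w_i^\top g+x_i^\top p(z_i))^2]\asymp|g|^2+\int_{-1}^1|p|^2dz.\tag{17}$$

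We use two facts about Legendre polynomials [Szegő (1975)]. On $\mathcal P_K$, the supremum of $\|p\|_\infty^2/\int|p|^2dz$ is at most $CK^2$, and the supremum of $p_l(z_0)^2/\int|p|^2dz$ is of exact order $K$.

*The limit distributions.* Normalize $X_i=X_{2K,i}$ so that $E[X_iX_i^\top]=I$, and let $\ell$ represent $p_l(z_0)$ in these coordinates. The model of degree $k\le2K$ corresponds to an orthogonal projection $P_k$, and $\psi_{k,i}=\ell^\top P_kX_i$. By (17),

$$|X_i|\le CK,\qquad|P_k\ell|^2\asymp K\quad(K\le k\le2K).$$

The average $\bar\ell$ of the $P_k\ell$ over $K\le k<2K$ satisfies $P_K\bar\ell=P_K\ell$, so $|\bar\ell|^2\asymp K$ as well. Therefore $V_K\asymp\bar V_K\asymp K$.

Let $\hat Q=n^{-1}\sum_iX_iX_i^\top$. Rudelson's inequality [Belloni et al. (2015), Lemma 6.2] gives

$$E\|\hat Q-I\|\le C\big(K\sqrt{\log K/n}+K^2\log K/n\big)\to0.$$

Let $\eta_{k,i}=w_i^\top(\gamma-\gamma_k)+x_i^\top(\beta-\beta_k)(z_i)$. Then $E[P_kX_i\eta_{k,i}]=0$ and $E\eta_{k,i}^2\le CK^{-2s}$. On the event $\|\hat Q-I\|\le1/2$,

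$$\hat\beta_{k,l}(z_0)-\beta_{k,l}(z_0)=\ell^\top(P_k\hat QP_k)^+\,\frac1n\sum_iP_kX_i(u_i+\eta_{k,i}),$$

where $+$ denotes the Moore–Penrose inverse, and $\|(P_k\hat QP_k)^+-P_k\|\le2\|\hat Q-I\|$.

On this event, the term involving $\eta_{k,i}$ has expected absolute value at most $C\sqrt{K/n}\,K^{1-s}$. In the other term, replacing $(P_k\hat QP_k)^+$ with $P_k$ causes an error that, given the regressors, has mean zero and standard deviation at most $C\sqrt{K/n}\,\|\hat Q-I\|$. Both bounds are uniform in $k$. Hence, up to $o_p(\sqrt{K/n})$, the two centered estimators equal $n^{-1}\sum_i\psi_{K,i}u_i$ and $n^{-1}\sum_i\bar\psi_{K,i}u_i$.

The fourth-moment Lyapunov ratios of these sums are at most $CK^2/n\to0$. This proves both limit theorems along any sequence of distributions, and hence uniformly.

*The bias.* Let $p^*\in\mathcal P_K$ be a best uniform approximation to $\beta$. For $k\ge K$, (17) gives $|\gamma_k-\gamma|\le Ce_K(\beta)$. The matrix function $\Gamma(z)=(\lambda M(z))^{-1}f(z)E[x_iw_i^\top|z_i=z]$ is bounded. The normal equations give $\beta_k=\Pi_k[\beta+\Gamma(\gamma-\gamma_k)]$, so

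$$b_k=\big(\Pi_k[\beta-p^*+\Gamma(\gamma-\gamma_k)]\big)_l(z_0)-(\beta-p^*)_l(z_0).$$

Theorem 2.1 now gives $|b_K|\le CK^{\theta-s}$. Lemma A.3, applied to $\beta-p^*$ and to the columns of $\Gamma$, gives the bound in Theorem 2.3.

For the lower bound, every $M\in\mathcal M_d(\Lambda)$ arises from an admissible design. Take $f=\lambda M_{11}$, with $\lambda$ the normalizing constant. Let $x_i$ have first coordinate $1$ and conditional second moment matrix $M/M_{11}$; an affine function of independent random signs achieves this. Let $w_i$ and $u_i$ consist of further independent signs. Then $\Gamma=0$, so Theorem 2.1 gives Theorem 2.2(ii). Part (iii) follows from parts (i) and (ii). $\square$

PROOF OF THEOREM 4.1. The Christoffel–Darboux formula gives

$$\int_{-1}^1(z-z_0)^2\kappa^2M\,dz=A_K^2\{p_K(z_0)^2+p_{K+1}(z_0)^2\},\tag{18}$$

where $A_K$ is the ratio of the leading coefficients of $p_K$ and $p_{K+1}$. The reciprocal of the leading coefficient of $p_K$ is the least norm of a monic polynomial of degree $K$. Comparison with the Legendre weight therefore shows that $A_K\asymp1$.

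By (8), the left side of (18) is at most $C\int|t|^2|U|^2\omega\le CK^{1-\alpha}=CK^{2\theta}$. This proves the upper bound.

Now let $M$ satisfy (14). By (8) and (9), for small $\delta$,

$$\int_{|z-z_0|\le\delta}|\kappa|\,dz\le C(1+K\delta)^\theta+C\delta^{1/2}K^\theta.$$

For a small fixed $\delta$ and large $K$, it follows that $\int_{|z-z_0|>\delta}|\kappa|\,dz\ge c_rK^\theta/2$. By the Cauchy–Schwarz inequality, the left side of (18) is then at least a constant times $K^{2\theta}$. The last assertion follows from the Baire argument used for Theorem 2.1(iii). $\square$

It remains to prove the three lemmas.

LEMMA A.1. *Let $v\in\mathcal T_K$ and $H_v=|v|^2+|v'|^2/K^2$.*

(i) *For $j\ge0$, $|v^{(j)}(t)|\le C_jK^{j+1}\int(1+K|t-\tilde t|)^{-4}|v(\tilde t)|\,d\tilde t$.*

(ii) *If $m>0$ satisfies $m(t)\le(1+K|t-\tilde t|)m(\tilde t)$ for all $t,\tilde t$, then $\int m\omega_KH_v\le C\int m\omega|v|^2$. Also $H_v(0)\le CK\int\omega|v|^2$.*

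PROOF. Take a smooth compactly supported function $\varphi$ that equals one on $[-1,1]$. Then $v$ is reproduced by convolution with $(2\pi)^{-1}\sum_j\varphi(j/K)e^{ijt}$. Poisson summation bounds the derivatives of this kernel and gives (i).

By (i) and the Cauchy–Schwarz inequality,

$$H_v(t)\le CK\int(1+K|t-\tilde t|)^{-4}|v(\tilde t)|^2d\tilde t.$$

The function $\omega_K$ satisfies the same condition as $m$. So, for $\tilde m=m$ and for $\tilde m=m\omega_K$,

$$\int\tilde mH_v\le C\int\tilde m|v|^2,\qquad\sup\tilde mH_v\le CK\int\tilde m|v|^2.$$

By the second bound, the set $\{\omega\le c/K\}$ carries at most half of $\int m|v|^2$ when $c$ is small. Hence $\int m|v|^2\le CK\int m\omega|v|^2$, that is, $\int m\omega_K|v|^2\le C\int m\omega|v|^2$. Both claims in (ii) follow. $\square$

LEMMA A.2. *If $M$ is a measurable symmetric matrix function on the circle with $I\preceq M\preceq\Lambda I$, and $v\in\mathcal T_N$, then*

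$$\Big|\int v^\top Mv'\Big|\le N\cot\epsilon\int v^\top Mv.$$

PROOF. Let $d\ge2$, and put $\mu=\int v^\top Mv/\|v\|_2^2$. From $(M-I)(\Lambda I-M)\succeq0$ we get

$$\|(M-\mu I)v\|_2^2\le(\Lambda-\mu)(\mu-1)\|v\|_2^2\le\frac{(\Lambda-1)^2}{4\Lambda}\mu^2\|v\|_2^2.$$

We have $\int v^\top v'=0$, $\|v'\|_2\le N\|v\|_2$ and $\cot\epsilon=(\Lambda-1)/(2\sqrt\Lambda)$. The claim follows from the Cauchy–Schwarz inequality.

Now let $d=1$. We show that every nonnegative trigonometric polynomial $Q$ of degree at most $2N$ satisfies

$$\int T_+\le\frac{1-\epsilon\cot\epsilon}{\pi}\int Q,\qquad\text{where }T=\frac{Q'}{2N}-Q\cot\epsilon.\tag{19}$$

By (3), the constant in (19) equals $\cot\epsilon/(\Lambda-1)$. Thus (19) implies

$$\int MT\le\int T+(\Lambda-1)\int T_+\le0.$$

Taking $Q=v^2$, and then reflecting $t$, proves the lemma.

*Reduction to real zeros.* Normalize $\int Q=\pi$. The left side of (19) is convex in $Q$, so it suffices to consider extreme points of this compact convex set. Write $Q=Q_0\prod_{k=1}^m\sin^2((t-t_k)/2)$ with $Q_0>0$. If $m<2N$, we can add to $Q_0$ small multiples, of either sign, of a polynomial of degree one without changing $\int Q$. So an extreme point has $m=2N$. Hence we may assume that $Q=v^2$, where $v$ has degree $N$ and $2N$ real zeros. By continuity, we may also assume that the zeros are simple.

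The function $h=v'/(Nv)$ decreases from $+\infty$ to $-\infty$ between consecutive zeros of $v$, with $h'<0$. For real $\tau$, let $y_1,\ldots,y_{2N}$ be the solutions of $h=\tau$. Define

$$S(\tau)=\frac1{2N}\sum_kv(y_k)^2,\qquad D(\tau)=\sum_k\frac{v(y_k)^2}{|h'(y_k)|}.$$

Then $D$ is the density of the image of $v^2dt$ under $h$, so $\int_{\mathbb R}D\,d\tau=\pi$. Differentiation gives $dS/d\tau=-\tau D$.

*A differential inequality.* The polynomial $g=v'/N-\tau v$ has exactly the zeros $y_k$. The function $g_k=g/(2\sin((t-y_k)/2))$ is a combination of $2N$ orthogonal exponentials. Therefore

$$g'(y_k)^2=g_k(y_k)^2\le\frac N\pi\int g_k^2.$$

Laguerre's identity $\sum_kg_k^2=-g^2(g'/g)'=g'^2-gg''$ gives $\sum_k\int g_k^2=2\int g'^2$. Moreover,

$$\int g'^2\le N^2\int g^2\le\pi N^2(1+\tau^2).$$

Since $g'(y_k)=v(y_k)h'(y_k)$, we obtain

$$\sum_kv(y_k)^2h'(y_k)^2\le2N^3(1+\tau^2).$$

By Hölder's inequality, $2NS\le\{2N^3(1+\tau^2)\}^{1/3}D^{2/3}$. That is, $D\ge2S^{3/2}/\sqrt{1+\tau^2}$. Combining this with $dS/d\tau=-\tau D$ and integrating from $0$ in either direction gives

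$$S(\tau)^{-1/2}\ge S(0)^{-1/2}+\sqrt{1+\tau^2}-1.\tag{20}$$

*The initial value.* Integration by parts gives

$$\pi=\int_{\mathbb R}D\,d\tau=\int_{\mathbb R}\frac{S(0)-S(\tau)}{\tau^2}\,d\tau.$$

For $p>0$, the function $x\mapsto x^{-2}-(x+p)^{-2}$ is strictly decreasing on $x>0$. If $S(0)>1$, then (20) would therefore give $S(0)-S(\tau)>\tau^2/(1+\tau^2)$ for all $\tau\ne0$. The last integral would then exceed $\pi$. Hence $S(0)\le1$, and (20) yields $S(\tau)\le1/(1+\tau^2)$.

Finally, put $\tau_0=\cot\epsilon$, so that $T=v^2(h-\tau_0)$. Then

$$\int T_+=\int_{\tau_0}^\infty(\tau-\tau_0)D\,d\tau=\tau_0\int_{\tau_0}^\infty\frac{S}{\tau^2}\,d\tau\le\tau_0\int_{\tau_0}^\infty\frac{d\tau}{\tau^2(1+\tau^2)}=1-\epsilon\cot\epsilon.$$

This is (19). $\square$

LEMMA A.3. *For $M\in\mathcal M_d(\Lambda)$ and bounded $g$, $\sum_{k=K}^{2K-1}|(\Pi_kg)_l(z_0)|\le CK\|g\|_\infty$.*

PROOF. This is Freud's argument, written for matrix weights. Let $\|g\|_\infty\le1$, and let $\|\cdot\|$ be the norm of $L_2(M\,dz)$. Put $\mathcal D_j=\mathcal P_j\ominus\mathcal P_{j-1}$, and let $\pi_j$ be the norm of the functional $p\mapsto p_l(z_0)$ on $\mathcal D_j$. By (6), $\sum_{j\le2K}\pi_j^2\le CK$.

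The part of $g$ on $|z-z_0|\le1/K$ has norm at most $CK^{-1/2}$, so it contributes at most $C$ to each term. The remaining part equals $Th$, where $T$ is multiplication by $z-z_0$ and $\|h\|^2\le CK$. Let $h_j$ be the component of $h$ in $\mathcal D_j$.

The operator $T$ is symmetric, has norm at most $2$, and maps $\mathcal D_j$ into $\mathcal D_{j-1}+\mathcal D_j+\mathcal D_{j+1}$. Hence

$$\Pi_kTh=T\Pi_kh+\Pi_kTh_{k+1}-(I-\Pi_k)Th_k.$$

The first term vanishes at $z_0$, the second lies in $\mathcal D_k$, and the third lies in $\mathcal D_{k+1}$. Thus

$$|(\Pi_kTh)_l(z_0)|\le2\pi_k\|h_{k+1}\|+2\pi_{k+1}\|h_k\|.$$

Summing over $k$ and applying the Cauchy–Schwarz and Bessel inequalities completes the proof. $\square$
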